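\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\ord}{ord}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bX}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\PG}{\textup{PG}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\PGL}{\textup{PGL}}
\newcommand{\GQ}{\textup{GQ}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}

\title[The classification of flocks for large even $q$]{The classification of flocks of the quadratic cone in $\PG(3,q)$ for large even $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
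\keywords{Flocks, flock generalized quadrangles, $q$-clans, herds of ovals, Artin--Schreier covers}
\subjclass[2020]{Primary 51E12; Secondary 51E20, 51E21, 11G20}

\begin{abstract}
A flock of a quadratic cone in $\PG(3,q)$ is a set of $q$ planes that cut the cone, minus its vertex, into disjoint conics. For even $q$, five infinite families are known, and a complete list was available only for $q\leq64$. We classify the flocks for all sufficiently large even $q$, with no assumption on their automorphism groups: every flock generalized quadrangle of order $(q^2,q)$ is a classical, Fisher--Thas--Walker, Payne, Subiaco or Adelaide quadrangle. The main step is a matrix rank argument which places most of an arbitrary flock on algebraic curves of degree $O(\log q)$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}

Let $q$ be a prime power, and let $\mathcal K$ be the cone $X_1^2=X_0X_2$ of $\PG(3,q)$. A \emph{flock} of $\mathcal K$ consists of $q$ planes that miss the vertex and meet $\mathcal K$ in pairwise disjoint conics. Walker \cite{Walker} and Fisher and Thas \cite{FT} studied flocks as a source of translation planes. Thas \cite{Thas} then identified flocks with $q$-clans, the sets of matrices from which Kantor and Payne had built generalized quadrangles of order $(q^2,q)$. These are now called \emph{flock generalized quadrangles}. Each of them carries $q+1$ flocks, one for every line through its base point $(\infty)$; see \cite{BLP,Payne96}.

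For odd $q$, the $q+1$ flocks of a quadrangle are encoded by a BLT-set of the parabolic quadric in $\PG(4,q)$ \cite{BLT}. For even $q$, this role is played by a herd of ovals in $\PG(2,q)$ \cite{CPPR,OKP}. Flocks also give rise to hyperbolic fibrations \cite{BEP} and to spreads of Tits quadrangles \cite{BOPPR}.

Five infinite families are known for $q=2^e$. The classical (or linear) family and the Subiaco family \cite{CPPR} exist for both parities of $e$. The Fisher--Thas--Walker family \cite{FT,Walker} and the Payne family \cite{Payne85} exist for odd $e$, and the Adelaide family \cite{COP} exists for even $e$. The book \cite{CP} gives a full account. No further family has been found since 2003.

The flocks of even order $q\leq32$ are known, see \cite{BOPPR}, and the case $q=64$ was settled by computer in \cite{MPS}. The classification theorems that cover infinitely many $q$ all require symmetry or a special shape. For even $q$, Johnson \cite{Johnson} proved that semifield flocks are linear, and Penttila and Storme \cite{PS} determined the monomial flocks. For odd $q$, Nelson and Penttila \cite{NP} and Li and Xiang \cite{LX} determined the BLT-sets with a non-solvable transitive automorphism group; the solvable case is posed as a problem in \cite{LX}. The unrestricted problem has been regarded as out of reach; see the introduction of \cite{MPS}.

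Here we solve the unrestricted problem for all but finitely many even $q$.

\begin{thm}\label{thm_main}
There is an absolute constant $e_0$ with the following property. If $q=2^e$ and $e\geq e_0$, then every flock generalized quadrangle of order $(q^2,q)$ is isomorphic to one of the following:
\begin{enumerate}
\item the classical quadrangle $H(3,q^2)$;
\item the Fisher--Thas--Walker quadrangle, with $e$ odd;
\item the Payne quadrangle, with $e$ odd;
\item the Subiaco quadrangle;
\item the Adelaide quadrangle, with $e$ even.
\end{enumerate}
\end{thm}

Since the automorphism groups of these quadrangles are known, we also obtain the list of flocks.

\begin{thm}\label{thm_flocks}
Let $q=2^e$ with $e\geq e_0$. Up to projective equivalence, the flocks of $\mathcal K$ are as follows.
\begin{enumerate}
\item For odd $e$ there are five: the linear flock, the Fisher--Thas--Walker flock, the Subiaco flock and the two Payne flocks.
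\item For even $e$ there are three: the linear, Subiaco and Adelaide flocks.
\end{enumerate}
\end{thm}

The proof is effective, but we have not computed $e_0$, and the range $7\leq e<e_0$ remains open.

In characteristic two, the flock condition prescribes the absolute trace of a rational function of two planes. We regard this condition as an identity between $q\times q$ matrices, with one term for each automorphism of $\F_q$. After multiplication by a suitable factor, the ranks of the terms decay geometrically. The first few terms then have a sum of unexpectedly small rank, and this forces polynomial relations on the flock. Bounding ranks through Frobenius twists goes back to Blokhuis and Moorhouse \cite{BM}, and the comparison of a low-rank polynomial matrix with a diagonal one is familiar from Croot, Lev and Pach \cite{CLP}. Once the flock lies on curves of small degree, we use the Weil bound and local analysis, in the spirit of the work of Caullery and Schmidt \cite{CS} on o-polynomials of small degree.

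Section \ref{sec:2} contains the geometric model and the algebraic tools. In Section \ref{sec:3} we show that most of a flock lies on curves of degree $O(e)$, and in Section \ref{sec:4} we derive local conditions on these curves. Sections \ref{sec:5} and \ref{sec:6} determine the curves in the inseparable and separable cases, and the two theorems are proved at the end of Section \ref{sec:6}. Section \ref{sec:7} records some consequences and open problems.

\section{Preliminaries}\label{sec:2}

From now on $q=2^e$, and $e$ is sufficiently large. All implied constants are absolute, and a quantity is called \emph{small} if it is $e^{O(1)}$. Let $k$ be the algebraic closure of $\F_q$, let $\tr:\F_q\to\F_2$ be the absolute trace, and put $\wp(z)=z^2+z$. Varieties are taken over $k$, and \emph{rational} means defined over $\F_q$. A bar denotes the $q$-th power map on constants.

We identify the plane $aX_0+bX_1+cX_2+X_3=0$ with the point $(a,b,c)$ of $\A^3$ and with the binary form $Q=aX^2+bXY+cY^2$. For a function $f$ and two points $s,t$, write $\Delta f=f_s+f_t$, and set
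\[
 \Delta:=\Delta b,\qquad G:=\Delta a\,\Delta c,\qquad K:=G/\Delta^2 .
\]
By \cite{Thas}, a set $\cB$ of $q$ rational points of $\A^3$ is a flock if and only if $Q_s+Q_t$ is anisotropic for all distinct $s,t\in\cB$. Equivalently,
\begin{equation}\label{eqn_flock}
 b_s\neq b_t\quad\text{and}\quad \tr K(s,t)=1\qquad\text{for all distinct }s,t\in\cB .
\end{equation}
We shall often use the identity
\begin{equation}\label{eqn_shift}
 K+\wp\Big(\frac{\lambda\,\Delta a}{\Delta}\Big)=\frac{\Delta a\,(\Delta c+\lambda\Delta+\lambda^2\Delta a)}{\Delta^2}.
\end{equation}
We put $F:=k(b)$, and a prime denotes the derivative with respect to $b$.

\subsection{Extended flocks}
The following model expresses the re-coordinatization of $q$-clans in \cite{BLP,OKP}. Let $\bX$ be the variety of classes $[v;a,c]$, where $v=(v_0,v_1)\neq0$ and $[\nu v;\nu^2a,\nu^2c]=[v;a,c]$ for $\nu\in k^\times$. It is fibred over the line $\bP^1$ with coordinate $b=v_1/v_0$. We identify the part $v=(1,b)$ with $\A^3$, and in general we put $Q=aX^2+v_0v_1XY+cY^2$. Let $\Gamma$ be the group generated by the following maps:
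\begin{enumerate}
\item[($\Gamma1$)] $[v;a,c]\mapsto[gv;a,c]$, with $g\in\SL_2(q)$;
\item[($\Gamma2$)] adding the square of a rational linear form in $v$ to $a$ or to $c$;
\item[($\Gamma3$)] fixing $v$ and replacing $Q$ by $Q\circ g$, with $g\in\SL_2(q)$.
\end{enumerate}
Subsets of $\bX$ are \emph{equivalent} if they lie in one $\Gamma$-orbit. The group $\Gamma$ is transitive on the rational points of $\bX$. For three points $s_i=[v^{(i)};a_i,c_i]$ in distinct fibres, let $d_i$ be the determinant of the two vectors other than $v^{(i)}$, and set
\[
 \Arf(s_1,s_2,s_3):=\frac{(\sum_i d_i^2a_i)(\sum_i d_i^2c_i)}{(d_1d_2d_3)^2}.
\]
An \emph{extended flock} is a set of $q+1$ rational points of $\bX$, one in each rational fibre, such that $\Arf$ has trace $1$ on all its triples. Put $\infty:=[(0,1);0,0]$ and $\cB^*:=\cB\cup\{\infty\}$.

\begin{lemma}\label{lem_extended}
A set $\cB\subset\A^3$ is a flock if and only if $\cB^*$ is an extended flock. The group $\Gamma$ permutes the extended flocks. Two extended flocks with more than $q/2$ common points are equal.
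\end{lemma}

\begin{proof}
For points of $\A^3$, a direct calculation gives $\Arf(s,t,\infty)=K(s,t)$ and $\Arf(s,t,u)=K(s,t)+K(t,u)+K(u,s)$. This proves the first assertion.

Since $\sum d_iv^{(i)}=0$, the function $\Arf$ is invariant under ($\Gamma1$) and ($\Gamma2$), and $\sum d_i^2v^{(i)}_0v^{(i)}_1=d_1d_2d_3$. Hence the map $c\mapsto c+\lambda v_0v_1+\lambda^2a$ with $\lambda\in\F_q$ changes $\Arf$ by an element of $\wp(\F_q)$. These maps and the interchange of $a$ and $c$ generate ($\Gamma3$), so the second assertion follows.

Three of the points $(v_0^2:v_1^2:a)$ obtained from an extended flock cannot be collinear, as $\sum d_i^2a_i\neq0$. Together with $(0:0:1)$ they therefore form a hyperoval, and the same holds with $c$ in place of $a$. Two distinct hyperovals share at most $q/2+1$ points. Indeed, a line joining a common point to a fixed point of the first hyperoval only meets the second again in a point not on the first. This gives the last assertion.
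\end{proof}

The elements of $\Gamma$ fixing $\infty$ induce equivalences of $q$-clans, and moving another point of $\cB^*$ to $\infty$ is the ``shift and flip'' of \cite{BLP}. Write $\GQ(\cB)$ for the quadrangle of a flock $\cB$. We use the following known results.

\begin{thm}[\cite{BLP,CP,COP,Payne96}]\label{thm_known}
Let $e\geq6$.
\begin{enumerate}
\item[(i)] If $\cB_1^*$ and $\cB_2^*$ are equivalent, then $\GQ(\cB_1)\cong\GQ(\cB_2)$, and $\cB_2$ is projectively equivalent to one of the $q+1$ flocks of $\GQ(\cB_1)$. Two of these $q+1$ flocks are projectively equivalent exactly when the corresponding lines lie in one orbit of the stabilizer of $(\infty)$.
\item[(ii)] The quadrangles listed in Theorem \ref{thm_main} are pairwise non-isomorphic. The stabilizer of $(\infty)$ has two orbits on the lines through $(\infty)$ in the Payne quadrangle, and one orbit in the others.
\end{enumerate}
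\end{thm}

\subsection{The standard curves}
Call $(\bar w,w)$ a \emph{conjugate basis} if $w\in\F_{q^2}^2$ and $\det(w,\bar w)=1$. The group $\SL_2(q)$ is transitive on conjugate bases. In such a basis the coefficients of $Q$ are $\bar A,b,A$, where $A:=Q(w)$ and $\bar A:=Q(\bar w)$. The maps ($\Gamma2$) add to $A$ the square of an arbitrary $\F_{q^2}$-linear form in $v$. A map ($\Gamma1$) changes $A$ by such a square, so after a correction by ($\Gamma2$) it transforms $v$ and leaves $A$ unchanged.

Fix a conjugate basis, an element $\omega\in\F_{q^2}$ with $\omega+\bar\omega=1$, and an anisotropic rational form $Q_0$ whose $XY$-coefficient is $1$. The \emph{standard curves} are the closures in $\bX$ of the following curves:
\begin{enumerate}
\item[(C1)] $Q=b\,Q_0$;
\item[(C2)] $(a,b,c)=(\beta,\beta^2,\beta^3)$, for $e$ odd;
\item[(C3)] $(a,b,c)=(\mu,\mu^3,\mu^5)$, for $e$ odd;
\item[(C4)] $A^3=(b+\omega)^5(b+\bar\omega)$ and $A\bar A=(b+\omega)^2(b+\bar\omega)^2$, for $e$ even;
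\item[(C5)] $A=(b^2+\omega)^3/(b^2+\bar\omega)^2$ and $\bar A=(b^2+\bar\omega)^3/(b^2+\omega)^2$.
\end{enumerate}
Each has at most one rational point in each fibre. For (C3) and (C4), this holds because $3\nmid q-1$ and $3\nmid q+1$, respectively.

\subsection{Ranks of tensors}
Let $Z\in L\otimes_k\tilde L$, where $L$ and $\tilde L$ are commutative $k$-algebras. We view $Z$ as a function of two points $s,t$, and write $\rk Z$ for its tensor rank. Then
\[
 \rk(Z\tilde Z)\leq\rk Z\cdot\rk\tilde Z,\qquad \rk Z^2\leq\rk Z,\qquad \rk G\leq4,\qquad \rk\Delta^n\leq2^{\mathrm{wt}(n)},
\]
where $\mathrm{wt}(n)$ is the number of ones in the binary expansion of $n$. Applying a $k$-linear map to either factor does not increase the rank. Applying injective maps to subspaces $U,\tilde U$ with $Z\in U\otimes\tilde U$ preserves it. If $Z$ has polynomial entries and $\mathcal S$ is a finite set of points, we write $\rk_{\mathcal S}Z$ for the rank of the matrix $(Z(s,t))_{s,t\in\mathcal S}$.

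Now let $O=k[[u]]$, let $b\in O$ be non-constant, and put $\pi=b+b(0)$. For $Z\in O\otimes O$, let $\rho_R(Z)$ be the rank of the image of $Z$ in $O/(\pi^R)\otimes O/(\pi^R)$.

\begin{lemma}\label{lem_local}
If $R$ and $n$ are powers of $2$, then
\[
 \rho_{Rn}(Z^n)\leq\rho_R(Z)\qquad\text{and}\qquad \rho_{Rn}\big(\Delta^{R(n-1)}Z\big)\geq n\,\rho_R(Z).
\]
\end{lemma}

\begin{proof}
The first inequality follows by raising a shortest expression for $Z$ modulo $(\pi_s^R,\pi_t^R)$ to the $n$-th power. For the second, lift a basis of $O/(\pi^R)$ to elements $\epsilon_i\in O$. The products $\epsilon_i\pi^{Rl}$ with $0\leq l<n$ form a basis of $O/(\pi^{Rn})$, so a tensor is an $n\times n$ block matrix. We have $\Delta^{R(n-1)}=\sum_{l+l'=n-1}\pi_s^{Rl}\pi_t^{Rl'}$. Hence the block $(l,l')$ of $\Delta^{R(n-1)}Z$ is zero for $l+l'<n-1$, and it equals the block $(0,0)$ of $Z$ for $l+l'=n-1$. The latter has rank $\rho_R(Z)$.
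\end{proof}

\begin{lemma}\label{lem_generic}
Let $L$ and $\tilde L$ be fields containing $F$, and let $N$ be a power of $2$. If $Z\in L\otimes_k\tilde L$ has nonzero image in $L\otimes_F\tilde L$, then $\rk(\Delta^{N-1}Z)\geq N$.
\end{lemma}

\begin{proof}
Choose $F$-linear maps $L\to F$ and $\tilde L\to F$ whose product does not kill the image of $Z$. They commute with multiplication by $\Delta$, and they send $Z$ to some $Z_0\in F\otimes_kF$ that is not identically zero on the diagonal. Expand $Z_0$ at a point $b_0\in k$ where it is regular and $Z_0(b_0,b_0)\neq0$, and apply Lemma \ref{lem_local} with $R=1$ and $n=N$.
\end{proof}

\subsection{Artin--Schreier classes and the Weil bound}
We need two elementary facts about Laurent series. First,
\begin{equation}\label{eqn_AS}
 \sum_if_iu^{-i}\in\wp\big(k((u))\big)\iff \sum_{j\geq0}f_{2^ji}^{\,2^{-j}}=0\ \text{ for every odd }i\geq1 .
\end{equation}
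Secondly, call $f\in\F_q((u))$ \emph{inert} if it is congruent modulo $\wp(\F_q((u)))$ to a constant of trace $1$. An inert series has no pole of odd order, and if it is regular then its constant term has trace $1$.

The next statement is the Hasse--Weil theorem for a curve and for its cover $y^2+y=f$; see \cite[Proposition 3.7.8 and Theorem 5.2.3]{Stich}.

\begin{thm}\label{thm_weil}
Let $C$ be a smooth projective geometrically irreducible curve of genus $g$ over $\F_q$. Then $|C(\F_q)|=q+O((g+1)\sqrt q)$. If $f\in\F_q(C)$ has degree $n$ and $f\notin\wp(\F_q(C))+\F_q$, then
\[
 \sum_t(-1)^{\tr f(t)}=O\big((g+n)\sqrt q\big),
\]
where $t$ runs over the rational points at which $f$ is regular.
\end{thm}

\section{The reduction to curves of small degree}\label{sec:3}

Let $\cB$ be a flock. In this section the letters $J,M,N,T$ denote powers of $2$. Let $\cP(N,J)$ be the space of polynomials of degree at most $N$ in $b$ and of total degree at most $J$ in $a,c$. Define
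\[
 Y_N:=\Delta^{N+1}\sum_{2^{i+1}\leq N}K^{2^i}=\sum_{2^{i+1}\leq N}G^{2^i}\Delta^{N+1-2^{i+1}} ,
\]
where $i\geq0$. Let $Y_{N,J}$ be the part of this sum with $2^i<J$, and put $Y_N^*:=Y_{N,64}$ for $N\geq64$. Then $Y_{N,J}\in\cP(N,J)\otimes\cP(N,J)$. The $i$-th term has rank at most $4N/2^i$, so
\begin{equation}\label{eqn_tail}
 \rk(Y_N+Y_{N,J})\leq8N/J .
\end{equation}

\subsection{Two rank inequalities}

\begin{lemma}\label{lem_rank}
Let $2\leq N\leq q$ and $4\leq2M\leq T\leq q$. Then
\begin{enumerate}
\item[(i)] $\rk_\cB Y_N\leq4+8q/N$;
\item[(ii)] $\rk_\cB(\Delta^{T-2M}Y_M)\leq(4e+2)T/M+8q/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Off the diagonal of $\cB\times\cB$ we have $\sum_{i<e}K^{2^i}=1$ and $\Delta^{q-1}=1$. Hence
\[
 Y_N=\Delta^{N+1}+\sum_{N<2^{i+1}\leq q}G^{2^i}\Delta^N\Delta^{q-2^{i+1}} .
\]
This also holds on the diagonal, where both sides vanish. The first term has rank at most $4$, and the $i$-th summand has rank at most $8q/2^{i+1}$. This proves (i). In the same way,
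\begin{align*}
 \Delta^{T-2M}Y_M=\Delta^{1+T-M}&+\sum_{M<2^{i+1}<T}G^{2^i}\Delta^{1+T-M-2^{i+1}}\\
 &+\sum_{T\leq2^{i+1}\leq q}G^{2^i}\Delta^{T-M}\Delta^{q-2^{i+1}}
\end{align*}
on $\cB\times\cB$. The first term has rank at most $2T/M$. In the first sum, $2^{i+1}$ is one of the binary digits of $T-M$, so each summand has rank at most $4T/M$. In the second sum, the $i$-th summand has rank at most $4(T/M)q/2^{i+1}$. Adding these bounds gives (ii).
\end{proof}

Let $N_1$ be the power of $2$ with $8\sqrt q\leq N_1<16\sqrt q$. By Lemma \ref{lem_rank}(i) and \eqref{eqn_tail},
\begin{equation}\label{eqn_half}
 \rk_\cB Y^*_{N_1}\leq4+N_1/8+N_1/8<N_1/2 .
\end{equation}

\subsection{From small rank to curves}
Call a surface \emph{special} if, after interchanging $a$ and $c$ if necessary, it is given by $c=(m')^2a+m$ for some $m\in F$.

\begin{lemma}\label{lem_surface}
Let $V$ be either $\A^3$ or an irreducible surface in $\A^3$ on which $b$ is not constant, and let $L=k(V)$. If $V$ is not special and $N\geq64$, then $Y_N^*$ has rank at least $N$ in $L\otimes L$.
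\end{lemma}

\begin{proof}
Suppose first that $1,a,c$ are linearly independent over $F$ in $L$. As $\dim V\geq2$, there is a nonzero $k$-derivation $\partial$ of $L$ with $\partial b=0$, and then $(\partial a,\partial c)\neq(0,0)$. Applied in the variable $s$, it kills every term of $Y_N^*$ with $i\geq1$. What remains is
\[
 \Delta^{N-1}\big(\partial a\otimes c+\partial c\otimes a+(c\,\partial a+a\,\partial c)\otimes1\big).
\]
The second factor is nonzero in $L\otimes_FL$, so Lemma \ref{lem_generic} applies.

Otherwise we may assume that $c=\ell a+m$ on $V$, with $\ell,m\in F$. Then $a$ is transcendental over $F$, and
\[
 G=\ell_sa_s^2+(a_t\Delta\ell+\Delta m)\,a_s+a_t(m_s+c_t).
\]
Only the terms $i=0,1$ contribute to the coefficient of $a_s^2$ in $Y_N^*$, which is therefore
\[
 \Delta^{N-1}\Big(\ell_s+\Big(a_t\frac{\Delta\ell}{\Delta}+\frac{\Delta m}{\Delta}\Big)^2\Big).
\]
The two quotients lie in $F\otimes_kF$. The image of the second factor in $F\otimes_FL=L$ is $\ell+(a\ell'+m')^2$. This is nonzero because $V$ is not special, and Lemma \ref{lem_generic} applies again.
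\end{proof}

\begin{lemma}\label{lem_special}
A special surface that is defined over $\F_q$ and has an equation in $\cP(N,64)$ contains $O(eN)$ points of $\cB$.
\end{lemma}

\begin{proof}
We may write the equation as $c=\lambda^2a+m$, where $m\in\F_q(b)$ has degree at most $N$ and $\lambda=m'$. Discard the at most $N$ points of $\cB$ at which $b$ is a pole of $m$, and let $\mathcal S$ be the set of the remaining points of $\cB$ on the surface. Apply \eqref{eqn_shift} with the constant $\lambda_s$. For distinct $s,t\in\mathcal S$, we find that $K(s,t)$ has the same trace as
\[
 Z(s,t):=\Delta a\Big(a_t\Big(\frac{\Delta\lambda}{\Delta}\Big)^2+\frac{\Delta m+m'_s\Delta}{\Delta^2}\Big).
\]
In both quotients the division is exact. Each is a polynomial of degree $O(N)$ in $b_s$ and $b_t$, divided by powers of the denominator of $m$ at $s$ and at $t$. Hence $\rk Z=O(N)$, and $Z(s,s)=0$. The matrix $\sum_{i<e}Z^{2^i}$ on $\mathcal S$ thus has rank $O(eN)$. It has zeros on the diagonal and ones elsewhere, so its rank is at least $|\mathcal S|-1$.
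\end{proof}

\begin{proposition}\label{prop_curves}
Let $\mathcal S\subseteq\cB$ and $N\geq64$, and suppose that $\rk_{\mathcal S}Y_N^*<N$. Then all but $O(eN)$ points of $\mathcal S$ lie on a union of at most $2^{12}$ irreducible curves. On each of them, $b$ is non-constant of degree at most $2^{12}$, while $a$ and $c$ have degree at most $128N$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_surface}, the tensor $Y_N^*$ has rank at least $N$ on $\A^3$. So restriction to $\mathcal S$ is not injective on $\cP(N,64)$, and some nonzero $\Phi\in\cP(N,64)$ vanishes on $\mathcal S$. Since $b$ is injective on $\cB$, the factors of $\Phi$ that involve only $b$ account for at most $N$ points.

Let $V$ be one of the at most $64$ other components of $\Phi=0$. If $V$ is special and defined over $\F_q$, then it contains $O(eN)$ points by Lemma \ref{lem_special}. In every other case there is a polynomial $\Psi_V\in\cP(N,64)$ that vanishes on $\mathcal S\cap V$ but not on $V$. For non-special $V$ this follows from Lemma \ref{lem_surface} as before. If $V$ is not defined over $\F_q$, take an equation of its Frobenius conjugate.

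Now apply B\'ezout's theorem in $\bP^1\times\bP^2$, with coordinates $b$ and $(1:a:c)$. The curves $V\cap\{\Psi_V=0\}$ together have degree at most $64^2$ over $\bP^1$, and degree at most $2\cdot64N$ with respect to the lines of $\bP^2$. In particular, at most $128N$ of their components lie in fibres of $b$, and each of these contains at most one point of $\cB$. The other components are the required curves.
\end{proof}

\subsection{Lowering the degree}

\begin{proposition}\label{prop_degree}
There are at most $2^{12}$ irreducible curves of degree $O(e)$, each containing at least $2^{-16}q$ points of $\cB$, which together contain more than $9q/10$ points of $\cB$.
\end{proposition}

\begin{proof}
By \eqref{eqn_half}, Proposition \ref{prop_curves} applies with $\mathcal S=\cB$ and $N=N_1$. The resulting curves with fewer than $2^{-16}q$ points of $\cB$ account for at most $q/16$ points. Let $C$ be one of the other curves. It suffices to prove that $C$ has degree $O(e)$.

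An element of $\cP(N,J)$ has degree at most $2^{12}N+2^8N_1J$ as a function on $C$. Put $T=2^{-30}q$ and $J=2^{-26}q/N_1$. Then a function in $\cP(T,J)$ that is nonzero on $C$ has at most $2^{-17}q$ zeros, so it does not vanish on $\cB\cap C$. Hence, for $2\leq M\leq T/2$, the rank of $\Delta^{T-2M}Y_{M,J}$ on $C$ equals its rank on $\cB\cap C$.

Fix a place of $C$ at which $a,b,c$ are regular, and define $\rho_R$ using its completed local ring. By Lemma \ref{lem_local}, Lemma \ref{lem_rank}(ii) and \eqref{eqn_tail},
\[
 \frac T{2M}\,\rho_{2M}(Y_{M,J})\leq\rk_{\cB\cap C}\big(\Delta^{T-2M}Y_{M,J}\big)\leq\frac{(4e+2)T+8q}M+\frac T{2M}\cdot\frac{8M}J .
\]
Using \eqref{eqn_tail} once more, we obtain $\rho_{2M}(Y_M)=O(e+M/J)$. Since $N_1/J=O(1)$, it follows that
\begin{equation}\label{eqn_taylor}
 \rho_{2M}(Y_M)=O(e)\qquad\text{for }2\leq M\leq2^{16}N_1 .
\end{equation}

Now take $M=2^{16}N_1$ and $64\leq N\leq\sqrt q$. Splitting the sum that defines $Y_M$ at $2^{i+1}=N$ gives
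\[
 \Delta^MY_N=\Delta^NY_M+\Delta\,(Y_{M/N})^N .
\]
Both $\Delta^N$ and $\Delta$ have rank $2$. So Lemma \ref{lem_local} and \eqref{eqn_taylor} yield
\[
 \rho_M(Y_N)\leq\rho_{2M}(\Delta^MY_N)\leq2\rho_{2M}(Y_M)+2\rho_{2M/N}(Y_{M/N})\leq c_1e
\]
for an absolute constant $c_1$. Choose $N=O(e)$ with $N\geq\max(64,2c_1e)$. Then $\rho_M(Y_N^*)\leq c_1e+N/8<N$. An element of $\cP(N,64)$ that is nonzero on $C$ has degree less than $M$, so it vanishes at our place to order less than $M$. Therefore $\rho_M(Y_N^*)$ is the rank of $Y_N^*$ on $C$, and $\rk_{\cB\cap C}Y_N^*<N$.

Apply Proposition \ref{prop_curves} again, now to $\cB\cap C$. It gives an irreducible curve of degree $O(e)$ that contains at least $2^{-29}q$ points of $C$. As $C$ has degree $O(\sqrt q)$, the two curves coincide.
\end{proof}

\section{Local conditions on the curves}\label{sec:4}

A \emph{pole} of a curve in $\bX$ is a place of its function field with no centre in $\bX$. For finite $b$ this means a pole of $a$ or $c$, and for $b=\infty$ it means a pole of $a/b^2$ or $c/b^2$. The curves of Proposition \ref{prop_degree} have $O(e)$ poles in total. Choose a point of $\cB$ whose fibre contains none of them, and move it to $\infty$ by an element of $\Gamma$. This multiplies degrees by a bounded factor. Thus, up to equivalence of $\cB^*$, we may assume the following.

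\smallskip
\emph{There are at most $2^{12}$ irreducible curves in $\A^3$, called the \textbf{carriers}, which together contain more than $4q/5$ points of $\cB$. Each has degree at most $e^2$, contains at least $q/e$ points of $\cB$, and has no pole over $b=\infty$.}
\smallskip

These properties are preserved by the elements of $\Gamma$ that fix $\infty$. A carrier meets its Frobenius conjugate in more than $e^4$ points, so it is defined over $\F_q$. Its genus and its number of singular points are small. We call it \emph{separable} or \emph{inseparable} according as its function field is separable over $F$ or not. In the latter case, $b$ is a square in that field.

\begin{lemma}\label{lem_fibre}
Let $\tilde C$ and $C$ be carriers, possibly equal, with function fields $\tilde L$ and $L$ over $k$. Let $s$ be the variable on $\tilde C$ and $t$ the variable on $C$. The following identities hold in $\tilde L\otimes_FL$.
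\begin{enumerate}
\item[(i)] If $C$ is separable, then $\Delta a\,\Delta c=(a'_t\,\Delta c+c'_t\,\Delta a)^2$.
\item[(ii)] If $C$ is inseparable, then $(\partial a)_t\,\Delta c+(\partial c)_t\,\Delta a=0$ for every $k$-derivation $\partial$ of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $N=N_1$. An element of $\cP(N,64)$ that is nonzero on a carrier has at most $(N+64)e^2<q/e$ zeros there. So \eqref{eqn_half} shows that $Y_N^*$ has rank less than $N/2$ in $\tilde L\otimes_kL$.

In case (ii) we have $\partial b=0$. Applying $\partial$ in the variable $t$ turns $Y_N^*$ into $\Delta^{N-1}\partial G$, and Lemma \ref{lem_generic} gives the identity.

In case (i), let $\partial$ and $\partial^{[2]}$ be the first two Hasse derivatives with respect to $b_t$. Both kill fourth powers, and $Y_N^*$ is the sum of $\Delta^{N-4}(G\Delta^3+G^2\Delta)$ and $\Delta$ times a fourth power. Hence
\[
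 \Delta^2\,\partial^{[2]}Y_N^*=\Delta^{N-1}\big(G+(\partial G)^2+\Delta\,\partial G+\Delta^2\partial^{[2]}G\big).
\]
The left side has rank less than $N$. By Lemma \ref{lem_generic}, $G+(\partial G)^2$ vanishes in $\tilde L\otimes_FL$.
\end{proof}

For a point $s$ of a carrier $C$, we regard $K(s,\cdot)$ as a function on $C$.

\begin{lemma}\label{lem_class}
Every carrier $C$ contains a set $S\subseteq\cB$ of at least $q/(3e^2)$ non-singular points such that
\[
 K(s,\cdot)+K(\tilde s,\cdot)\in\wp(\F_q(C))\qquad\text{for all }s,\tilde s\in S .
\]
For every $s\in S$, the expansion of $K(s,\cdot)$ at $s$ is inert.
\end{lemma}

\begin{proof}
Suppose that $s_1,\ldots,s_{2e}\in\cB\cap C$ give functions $K(s_i,\cdot)$ that are pairwise incongruent modulo $\wp(\F_q(C))+\F_q$. Consider
\[
 \sum_t\Big(\sum_{i=1}^{2e}(-1)^{\tr K(s_i,t)}\Big)^2,
\]
where $t$ runs over the rational places at which all these functions are regular. By \eqref{eqn_flock}, the inner sum equals $-2e$ at all but a small number of the points of $\cB\cap C$. So the total is at least $(4-o(1))eq$. Expanding the square and using Theorem \ref{thm_weil}, we find that it is at most $(2+o(1))eq$, a contradiction.

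Thus fewer than $2e$ classes occur, and we let $S$ consist of the non-singular points in a most frequent class. For $s,\tilde s\in S$ we have $K(s,\cdot)+K(\tilde s,\cdot)=\wp(h)+\kappa$ with $h\in\F_q(C)$ and $\kappa\in\F_q$. Evaluating at a third point of $S$ gives $\tr\kappa=0$, which proves the first assertion. For $\tilde s\neq s$, the function $K(\tilde s,\cdot)$ is regular at $s$ and its value has trace $1$. This proves the second.
\end{proof}

In particular, a function on $C$ of small degree that vanishes at all but a small number of the points of $S$ is identically zero.

Let $P$ be a pole of a carrier. Since $b$ is regular at $P$, the most singular part of $Q$ at $P$ is the square of a linear form. So $k^2$ has a basis of determinant $1$ in which $a$ has a pole at $P$ and $\ord_Pc>\ord_Pa$. We call such a basis \emph{adapted} to $P$; its second vector is determined up to a scalar.

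\begin{lemma}\label{lem_pole}
Let $P$ be a pole of a carrier $C$ with function field $L$, and let $u$ be a local parameter at $P$. In a basis adapted to $P$, write $K(s,\cdot)=\sum_if_i(s)u^{-i}$ with $f_i\in L$. Then
\begin{enumerate}
\item[(i)] $\sum_{j\geq0}f_{2^ji}^{\,2^{-j}}$ is constant for every odd $i\geq1$;
\item[(ii)] $c$ is a square in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqn_shift}, the change of basis alters each $K(s,\cdot)$ by an element of $\wp(L)$. So Lemma \ref{lem_class} and \eqref{eqn_AS} show that the sum in (i) is constant on $S$, apart from a small number of points where it is undefined. Put $\theta=(b_s+b(P))^{-2}$ and $y=(b_t+b(P))^2$. Then
\[
 K=(a_tc_t+c_sa_t+a_sc_t+a_sc_s)\,(\theta+\theta^2y+\theta^3y^2+\cdots).
\]
The pole order of $K$ is small, so the $f_i$ with $i\geq1$ have small degree. Raising the sum in (i) to a small power of $2$ therefore gives an element of $L$ of small degree. This proves (i).

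Let $\alpha u^{-n}$ be the leading term of $a$ at $P$. The pole order of $K$ is less than $2n$, so (i) shows that $f_n$ is a square in $L$. The displayed expansion shows that $f_n$ is the sum of $\alpha\theta c$ and a polynomial in $\theta$. As $\theta$ is a square, so is $c$.
\end{proof}

\section{The inseparable case}\label{sec:5}

\begin{proposition}\label{prop_insep}
Suppose that $C$ is an inseparable carrier. Then $e$ is odd, $C$ is equivalent to the curve \textup{(C2)}, and there is no other inseparable carrier.
\end{proposition}

\begin{proof}
Let $L=k(C)$. Since $b$ is a square in $L=k(a,b,c)$, we may assume that $a$ is not a square. Put $\ell=dc/da$. Lemma \ref{lem_fibre}(ii) gives $\Delta c=\ell_t\Delta a$ in $L\otimes_FL$, that is,
\[
 c\otimes1+a\otimes\ell+1\otimes(c+\ell a)=0 .
\]
As $1$ and $a$ are independent over $F$, it follows that $c=\ell a+m$ with $\ell,m\in F$. The functions $\ell$ and $m$ are defined over $\F_q$ and have small degree.

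Take $s\in S$ such that $\ell$ and $m$ are regular at $b_s$ and $\Delta a$ is a local parameter at $s$. This excludes a small number of points. Put $\lambda_s=\sqrt{\ell_s}$. We have $\Delta c+\ell_s\Delta a=a_t\Delta\ell+\Delta m$. Hence, by \eqref{eqn_shift}, the expansion of $K(s,\cdot)$ at $s$ is congruent modulo $\wp$ to
\begin{equation}\label{eqn_insep}
 (\ell'_sa_s+m'_s+\lambda_s)\frac{\Delta a}{\Delta}+\ell'_s\frac{(\Delta a)^2}{\Delta}+\Delta a\cdot(\text{a regular function}).
\end{equation}
This series is inert by Lemma \ref{lem_class}. Since $\Delta$ has positive even order at $s$, the first coefficient must vanish; otherwise there would be a pole of odd order. Moreover $\ell'_s\neq0$, for otherwise the series would vanish at $s$. We conclude that $\ell'\neq0$ and that
\begin{equation}\label{eqn_insep2}
 (\ell')^2a^2=(m')^2+\ell
\end{equation}
holds identically on $C$.

If $\tilde C$ is any inseparable carrier, then Lemma \ref{lem_fibre}(ii) shows that $c=\ell a+m$ on $\tilde C$, with the same $\ell$ and $m$. So \eqref{eqn_insep2} also holds on $\tilde C$, and $\tilde C=C$.

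By \eqref{eqn_insep2} we have $a^2\in F$, so $L=F(a)=k(\beta)$ with $\beta^2=b$. Write $a_\beta$ and $c_\beta$ for the derivatives with respect to $\beta$. Differentiating \eqref{eqn_insep2} with respect to $b$ gives $\ell'a_\beta^2=1$. Thus \eqref{eqn_insep} is regular at $s$ with value $1$. Hence $\tr1=1$, and $e$ is odd.

If $C$ had a pole, then Lemma \ref{lem_pole}(ii) would give a nontrivial $k$-linear relation between $a_\beta$ and $c_\beta$. This is impossible, since $\ell=c_\beta/a_\beta$ is not constant. So $a$ and $c$ are polynomials in $\beta$ of degree at most $4$. Write $a_\beta=a_1+a_3b$ and $c_\beta=c_1+c_3b$. Then $a_1c_3+a_3c_1=\ell'a_\beta^2=1$. The maps ($\Gamma3$) act on the pair $(a_\beta,c_\beta)$ through all of $\SL_2(q)$, so we may assume that $a_\beta=1$ and $c_\beta=b$. Now
\[
 a=a_0+\beta+a_2b+a_4b^2,\qquad c=c_0+c_2b+\beta^3+c_4b^2,\qquad \ell=b,\qquad m=c+ab .
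\]
In these coordinates \eqref{eqn_insep2} reads $a+m'+\beta=0$, which simplifies to $a_2b+c_2=0$. So $a_2=c_2=0$, and ($\Gamma2$) takes $C$ to the curve (C2).
\end{proof}

\section{The separable case}\label{sec:6}

In this section $C$ is a separable carrier with function field $L$, and $d=[L:F]$. We write $Q'=a'X^2+XY+c'Y^2$, which is a form with two distinct zeros in $\bP^1$. For distinct points $s,t$ in one fibre, the form $Q_s+Q_t=\Delta a\,X^2+\Delta c\,Y^2$ has the single zero
\[
 z(s,t):=\big(\sqrt{\Delta c}:\sqrt{\Delta a}\big),
\]
which records the direction of the line $st$. Lemma \ref{lem_fibre}(i) says that $z(s,t)$ is a zero of $Q'_t$.

\begin{lemma}\label{lem_triangle}
The curve $C$ is the only carrier, and $d\in\{1,3\}$. If $d=3$, then the generic fibre of $C$ consists of three non-collinear points. Moreover, $Q'_s$ is irreducible over $\F_q$ for all but a small number of the points $s\in S$.
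\end{lemma}

\begin{proof}
Take $s\in S$ such that, over $b_s$, no carrier has a pole or a singular point, no two carriers meet, and every separable carrier is unramified. This excludes a small number of points. The function $K(s,\cdot)$ is regular at $s$ with value $a'_sc'_s$. By Lemma \ref{lem_class} this value has trace $1$, so $Q'_s$ is irreducible over $\F_q$.

Let $\Sigma$ be the set of all points of carriers in the plane $b=b_s$. The direction from $s$ to any other point of $\Sigma$ is a zero of $Q'_s$, and so it is not rational. Thus $s$ is the only rational point of $\Sigma$. An inseparable carrier would contribute a further rational point by Proposition \ref{prop_insep}. Hence all carriers are separable, and every point of $\Sigma$ lies on at most two of the lines spanned by $\Sigma$.

Suppose that $|\Sigma|>1$. The Frobenius map fixes $s$ and $\Sigma$ but moves each of these lines through $s$, so $\Sigma$ is not collinear. If three points of $\Sigma$ were collinear, then a point off their line would lie on three lines. So no three are collinear, each point lies on $|\Sigma|-1$ lines, and $|\Sigma|=3$.

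The number $|\Sigma|$ is the sum of the degrees of $b$ on the carriers. If there were several carriers, one of them would have degree $1$, and so would have a rational point in every rational fibre without a pole. Applying the above argument to another carrier then gives a contradiction.
\end{proof}

\subsection{The curves with a pole}

\begin{proposition}\label{prop_subiaco}
If $C$ has a pole, then $C$ is equivalent to the curve \textup{(C5)}.
\end{proposition}

\begin{proof}
Let $P$ be a pole, and let $w$ be the second vector of a basis adapted to $P$. By Lemma \ref{lem_pole}(ii), $Q'(w)=0$ identically. Since some $Q'_s$ is irreducible over $\F_q$, we may scale $w$ so that $(\bar w,w)$ is a conjugate basis. Then $Q'(\bar w)=0$ as well. A triangle has sides in three different directions, so Lemma \ref{lem_triangle} gives $d=1$.

We work in this basis, which is adapted to $P$. Thus $c=A$ and $a=\bar A$ have derivative zero, and they are conjugate elements of $\F_{q^2}(x)$, where $x=b^2$. Let $x_0=x(P)$, and put $\xi=x_s+x_0$ and $y=x_t+x_0$. Regarding $a$ and $c$ as functions of $x+x_0$, write
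\[
 K=\frac{(a(\xi)+a(y))(c(\xi)+c(y))}{\xi+y}=\sum_if_i(\xi)\,y^{-i},\qquad f_i\in k(\xi).
\]
Since $y$ is the square of a local parameter at $P$, the conclusion of Lemma \ref{lem_pole}(i) holds for these $f_i$. In particular, if $i$ exceeds half the pole order of $K$ in $y$, then $f_i$ is a square in $k(\xi)$, and it is constant when $i$ is odd.

If $c$ had a pole at $y=0$, the leading coefficient of $K$ would be a nonzero multiple of $1/\xi$, which is not a square. So $c$ is regular there. Subtract a linear polynomial from $c$ to obtain $\tilde c$ with $\tilde c(y)=O(y^2)$. This changes the $f_i$ with $i\geq1$ only by constants, so we may use $\tilde c$ in place of $c$. We have $\tilde c\neq0$; otherwise $c$ and its conjugate $a$ would be linear in $x$.

Write $a(y)=\alpha y^{-n}+\tilde\alpha y^{1-n}+\cdots$ with $\alpha\neq0$. Then $f_n=\alpha\tilde c(\xi)/\xi$ is nonzero and vanishes at $\xi=0$, so it is not constant. Hence $n$ is even, and $\tilde c(\xi)=\xi\gamma^2$ for some $\gamma\in k(\xi)$ with $\gamma(0)=0$. The next coefficient is
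\[
 f_{n-1}=\gamma^2(\alpha+\tilde\alpha\xi)/\xi .
\]
It is also nonzero and vanishes at $\xi=0$. For $n\geq4$ it would have to be constant, so $n=2$. Now $f_1+\sqrt{f_2}$ is constant and vanishes at $\xi=0$. This gives $\gamma=\sqrt\alpha\,\xi/(\alpha+\tilde\alpha\xi)$, and so
\[
 \tilde c(\xi)=\frac{\alpha\xi^3}{(\alpha+\tilde\alpha\xi)^2}.
\]

The function $c=\bar a$ has a pole at $x=\bar x_0$. Hence $\tilde\alpha\neq0$, and $\bar x_0=x_0+\alpha/\tilde\alpha$ is the only finite pole of $c$. As $c\in\F_{q^2}(x)$, we get $x_0\in\F_{q^2}\setminus\F_q$. A rational affine change of $b$ is induced by an element of $\Gamma$ fixing $\infty$, so we may assume that $x_0=\omega$. Then $\tilde\alpha=\alpha$, and up to linear polynomials in $x$,
\[
 A=\frac{(x+\omega)^3}{\alpha\,(x+\bar\omega)^2},\qquad \bar A=\frac{(x+\bar\omega)^3}{\bar\alpha\,(x+\omega)^2}.
\]
The leading coefficient of $a=\bar A$ at $x=\omega$ is $\alpha$, so $\alpha\bar\alpha=1$. Replacing $w$ by $\sqrt\alpha\,w$ gives another conjugate basis and multiplies $A$ by $\alpha$. The maps ($\Gamma2$) and ($\Gamma3$) now take $C$ to the curve (C5).
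\end{proof}

\subsection{The curves without poles}

\begin{proposition}\label{prop_nopole}
Suppose that $C$ has no pole. If $d=1$, then $C$ is equivalent to \textup{(C1)}. If $d=3$, then $C$ is equivalent to \textup{(C3)} for odd $e$, and to \textup{(C4)} for even $e$.
\end{proposition}

\begin{proof}
If $d=1$, then $a$ and $c$ are polynomials in $b$ of degree at most $2$. After applying ($\Gamma2$), we have $Q=b\,Q'$ with $Q'$ constant. This form is anisotropic by Lemma \ref{lem_triangle}, so it is $\SL_2(q)$-equivalent to $Q_0$.

Let $d=3$, and let $(a_i,c_i)$, for $i=1,2,3$, be the conjugates of $(a,c)=(a_1,c_1)$ over $F$. The traces $\sum a_i$ and $\sum c_i$ are rational polynomials in $b$ of degree at most $2$. The maps ($\Gamma2$) change neither $Q'$ nor the directions of the sides of the triangle. So we may assume that the sum of the three conjugates of $Q$ is $b$ times a constant rational form with $XY$-coefficient $1$. This constant form becomes $XY$ in a suitable basis, which is either a rational basis of determinant $1$ or a conjugate basis. In this basis,
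\begin{equation}\label{eqn_tracezero}
 a_1+a_2+a_3=c_1+c_2+c_3=0 .
\end{equation}

Let $\{i,j,l\}=\{1,2,3\}$. By \eqref{eqn_tracezero}, the side opposite the $i$-th vertex has direction $(\lambda_i:1)$, where $\lambda_i^2=c_i/a_i$. The $\lambda_i$ are distinct and conjugate over $F$, so none of them is constant. The zeros of $Q'$ at the $i$-th vertex are $\lambda_j$ and $\lambda_l$. Hence
\[
 a_i'=\frac1{\lambda_j+\lambda_l},\qquad c_i'=\frac{\lambda_j\lambda_l}{\lambda_j+\lambda_l}.
\]
Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the $\lambda_i$. Differentiating \eqref{eqn_tracezero} gives $\sigma_1^2=\sigma_2$ and $\sigma_2^2=\sigma_1\sigma_3$. If $\sigma_1\neq0$, then $\sigma_3=\sigma_1^3$ and $\prod_i(Z+\lambda_i)=(Z+\sigma_1)^3$, a contradiction. So $\sigma_1=\sigma_2=0$, and the $\lambda_i$ are the multiples of $\lambda:=\lambda_1$ by the cube roots of unity. It follows that
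\[
 a'=1/\lambda,\qquad c'=\lambda,\qquad \lambda^3\in F .
\]

Every derivative in $L$ is a square, so $\lambda=\mu^2$ with $\mu\in L$. Since $L/F$ is separable, $r:=\mu^3$ lies in $F$. Put $p:=a\lambda$, so that
\[
 a=p/\lambda,\qquad c=p\lambda,\qquad p^2=ac,\qquad p'=1 .
\]
By \eqref{eqn_tracezero}, the conjugates of $p$ satisfy $\sum p_i/\lambda_i=\sum p_i\lambda_i=0$. So they are equal, and $p\in F$. As $C$ has no pole, $p$ is a binary quadratic form in $v$. Its $v_0v_1$-coefficient is $1$, so it has two distinct zeros. Moreover, $a^3=p^3/r^2$ and $c^3=p^3r^2$ show that $2|\ord r|\leq3\ord p$ at every point of $\bP^1$. Since $r$ is not constant, it is a M\"obius function whose zero and pole are the zeros of $p$. In particular, $r$ determines $p$.

Suppose that our basis is rational. Then $r^4=(c/a)^3$ shows that $r$ is rational, and by ($\Gamma1$) we may assume that $r=b$. Then $p=b$ and $(a,b,c)=(\mu,\mu^3,\mu^5)$. The carrier has rational points in at least $4q/5$ fibres, so cubing is a bijection of $\F_q$. Thus $e$ is odd, and we obtain (C3).

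Suppose that our basis is a conjugate basis. Then $r\in\F_{q^2}(b)$ and $r\bar r=1$, so $r$ maps $\bP^1(\F_q)$ bijectively onto the group $U$ of $(q+1)$-th roots of unity. Two such M\"obius functions differ by an element of $\PGL_2(q)$. So we may assume that $r=(b+\omega)/(b+\bar\omega)$, and then $p=(b+\omega)(b+\bar\omega)$. The equations $A^3=p^3r^2$ and $A\bar A=p^2$ are those of (C4). At a rational point of $C$, we have $\lambda=A/p\in U$ and $r^2=\lambda^3$. As before, cubing must be a bijection of $U$, and so $e$ is even.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_flocks}]
Every extended flock is equivalent to $\cB^*$ for a flock $\cB$ as in Section \ref{sec:4}. By Proposition \ref{prop_insep} and Lemma \ref{lem_triangle}, there is exactly one carrier. By Propositions \ref{prop_insep}, \ref{prop_subiaco} and \ref{prop_nopole}, it is equivalent to a standard curve. Hence every extended flock is equivalent to one with more than $4q/5$ points on a standard curve.

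A standard curve has at most $q+1$ rational points. Two extended flocks that each have more than $4q/5$ points on it share more than $3q/5-1>q/2$ points, so they are equal by Lemma \ref{lem_extended}. The number of equivalence classes of extended flocks is therefore at most the number of standard curves. This number is four for odd $e$ and three for even $e$.

By Theorem \ref{thm_known}, the quadrangles listed in Theorem \ref{thm_main} provide four distinct classes for odd $e$ and three for even $e$. So there are no other classes. Both theorems now follow from Theorem \ref{thm_known}.
\end{proof}

\section{Concluding remarks}\label{sec:7}

Herds of ovals are equivalent to $q$-clans in characteristic two \cite{CPPR,OKP}. Theorem \ref{thm_main} therefore also determines all herds for $e\geq e_0$, and shows that they contain no new hyperovals. Likewise, Theorem \ref{thm_flocks} determines the translation planes that arise from flocks of the quadratic cone for these $q$.

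The even analogue of a transitive BLT-set is a flock quadrangle whose stabilizer of $(\infty)$ is transitive on the lines through $(\infty)$. For $e\geq e_0$, these are exactly the classical, Fisher--Thas--Walker, Subiaco and Adelaide quadrangles. This settles the even counterpart of the problem considered in \cite{LX,NP} for large $q$, for solvable and non-solvable groups alike.

Two problems remain. The first is to treat the range $7\leq e<e_0$. The list in Theorem \ref{thm_flocks} is also complete for $q=32$ and $q=64$ \cite{BOPPR,MPS}, and we expect it to be complete for all $e\geq5$. The second concerns odd $q$, about which our proof says nothing. There the flock condition involves the quadratic character, which is a product of Frobenius twists, whereas the trace is a sum of them. It would be interesting to find a substitute for Lemma \ref{lem_rank} for BLT-sets in a fixed odd characteristic.

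\end{document}
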